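\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper,textwidth=140mm,textheight=210mm,centering]{geometry}
\usepackage{amsmath,amsthm,amssymb,tikz-cd}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{example*}{Example}
\newtheorem{question}[theorem]{Question}

\renewcommand{\H}{\mathcal H}
\renewcommand{\O}{\mathcal O}
\renewcommand{\AA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fp}{\mathfrak p}
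\newcommand{\ep}{\varepsilon}
\newcommand{\me}{\tilde\alpha}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\RHom}{\mathbf R\mathcal Hom}
\newcommand{\sExt}{\mathcal Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ecodim}{ecodim}

\title[$K$-regularity and defining equations]{On $K$-Regularity and the Singularities of Defining Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a form of Vorst's conjecture in which the dimension does not appear. In characteristic zero, a $K_{2c+1}$-regular affine variety is regular at every point of embedding codimension at most $c$. Nothing is assumed about the type of the singularities. The theorem follows from an inequality that bounds the $K$-regularity of an arbitrary affine variety by the minimal exponent of any one of its minimal equations. For isolated hypersurface singularities, this inequality is Shen's sharp bound.
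\end{abstract}

\subjclass[2020]{14B05, 19E08, 14M10}
\keywords{$K$-regularity, Vorst's conjecture, minimal exponent, Du Bois complex, complete intersection}

\maketitle
\tableofcontents

The letter $F$ always denotes a field of characteristic zero. Varieties are reduced, separated and of finite type. They may be reducible.

\section{Introduction}

A scheme $X$ is called \emph{$K_n$-regular} when $K_n(X)\to K_n(X\times\AA^r)$ is bijective for every $r$. Regular schemes have this property for all $n$, and one would like to know how much of it a singular scheme can have. Vorst \cite{Vo} conjectured that a $K_{d+1}$-regular affine variety of dimension $d$ is regular. Corti\~nas, Haesemeyer and Weibel \cite{CHW} proved this in characteristic zero, and Kerz, Strunk and Tamme \cite{KST} proved it over perfect fields of positive characteristic.

Recent work suggests that the dimension should play no role. Haesemeyer and Weibel \cite{HW} showed that $K_2$-regular affine varieties are normal, and they roughly halved Vorst's bound for local complete intersections. Shen \cite{Sh} then proved that a $K_2$-regular affine local complete intersection of any dimension is regular. The same holds for affine toric varieties, by Haesemeyer and Henderson-Walshe \cite{HHW}. For finite quotient singularities, Satriano and Shen \cite{SS} showed that $K_1$-regularity is enough.

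In each of these regularity criteria, either the index grows with the dimension or the singularities belong to a special class. Our first theorem has neither restriction. The \emph{embedding codimension} of $X$ at a point $x$ is
\[\ecodim_xX=\dim_{\kappa(x)}\fm_x/\fm_x^2-\dim\O_{X,x}.\]

\begin{introthm}\label{A}
Let $X$ be an affine variety over $F$. If $X$ is $K_{2c+1}$-regular, then it is regular at every point $x$ with $\ecodim_xX\le c$.
\end{introthm}

Thus a $K_5$-regular closed subvariety of pure codimension two in $\AA^N$ is smooth, however large $N$ is and however many equations are needed to define it.

Theorem \ref{A} rests on a second result: the $K$-regularity of $X$ forces \emph{each} minimal equation of $X$ to define a mildly singular hypersurface. Here singularities are measured by Saito's minimal exponent $\me_x(f)$; see Section \ref{subsec:minexp}.

\begin{introthm}\label{B}
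Let $X$ be a closed subvariety of a smooth irreducible affine complex variety $Y$, and suppose that $X$ is $K_n$-regular for some integer $n$. Let $x\in X$ be a closed point, let $I\subset\O_{Y,x}$ be the ideal of $X$, and let $f\in I$.
\begin{enumerate}
\item If $f$ is a minimal generator of $I$, then
\[\me_x(f)\ge\left\lfloor\frac n2\right\rfloor.\]
\item Suppose that $x\in X_{\sing}$. Let $\Lambda\subset Y$ be an irreducible Cohen--Macaulay subvariety through $x$, not contained in $X$, such that $I\O_{\Lambda,x}=f\O_{\Lambda,x}$. If $\Lambda\cap X_{\sing}$ has codimension $t$ in $\Lambda$ at $x$, then
\[\me_x(f)\ge\left\lfloor\frac{n+t}2\right\rfloor.\]
\end{enumerate}
\end{introthm}

For a hypersurface of dimension $d$ with an isolated singularity we may take $\Lambda=Y$ and $t=d+1$. Then (2) reads $\me_x(f)\ge\lceil (n+d)/2\rceil$. This is the condition that characterizes $K_n$-regularity in \cite[Theorem A]{Sh}, so the inequality is optimal. Theorem \ref{B} extends the necessity of that condition to all singularities.

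\begin{example*}
Suppose that one minimal equation of $X$ at $x$ has the form
\[f=a_1b_1+\dots+a_sb_s,\qquad a_i(x)=b_i(x)=0.\]
The hypersurface $f=0$ is singular where all the $a_i$ and $b_i$ vanish, so $\me_x(f)<s+1$ by Theorem \ref{thm:minexp}(2). Hence $X$ is not $K_{2s+2}$-regular. This holds whatever the dimension, the codimension and the remaining equations of $X$ may be.
\end{example*}

Equations with large minimal exponent behave like independent variables. This gives the following structural result, which explains why the codimension appears in Theorem \ref{A}.

\begin{introthm}\label{C}
In the setting of Theorem \ref{B}, any $r\le n/2$ members of a minimal generating set of $I$ form a regular sequence.
\end{introthm}

\medskip
Like \cite{Sh}, we start from the description of $K$-regularity in \cite{CHW,CHWW}. It compares the derived exterior powers $\LL^p_X$ of the cotangent complex with the Du Bois complexes $\DB^p_X$. The argument in \cite{Sh} continues with vanishing and reflexivity theorems that are special to complete intersections. We instead compare $X$ with the hypersurface $H=(f=0)$ that contains it.

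The minimal free resolution of $\LL^p_H$ over $\O_{Y,x}$ ends in a single generator $\eta_p$. In Section \ref{sec:hypersurface} we show that $H$ is $k$-Du Bois if $\eta_0,\dots,\eta_k$ remain nonzero in the derived fibres of the Du Bois complexes of $H$ at $x$. In Section \ref{sec:equations} we show that $\eta_p$ always remains nonzero in the derived fibre of $\LL_X^p$. The $K$-regularity of $X$ then carries it to $\DB_X^p$, so it cannot have vanished in $\DB^p_H$.

Three earlier ideas enter the proof. Our computation with Hodge ideals follows Musta\c t\u a, Olano, Popa and Witaszek \cite{MOPW}. Detecting classes like $\eta_p$ on a quotient of a Tate resolution goes back to Avramov and Vigu\'e-Poirrier \cite{AV}. Passing from equations with small singular locus to complete intersections is familiar from work on Hartshorne's conjecture; see Faltings \cite{Fa} and Erman, Sam and Snowden \cite{ESS}. For cones over smooth projective varieties of small codimension, that conjecture and Shen's theorem together predict Theorem \ref{A}. Our proof is unconditional and uses no grading.

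We do not settle whether $K_2$-regularity implies regularity for all affine varieties, and we do not claim that the index $2c+1$ is optimal. Corollary \ref{cor:K2} gives a condition under which our method reaches $K_2$.

\section{Preliminaries}

\subsection{The cotangent complex and the Du Bois complexes}\label{subsec:complexes}
Let $X$ be a variety over $F$, and let $F_0\subset F$ be a subfield. For $p\ge0$ there are natural maps
\[\varphi^p_X\colon\LL^p_{X/F_0}\to\Omega^p_{X/F_0}\to\DB^p_{X/F_0}.\]
We put $C^p_{X/F_0}=\Cone(\varphi^p_X)$, and we drop $F_0$ from the notation when $F_0=F$. The following facts are standard; see \cite[Section 2]{Sh}.
\begin{itemize}
\item The map $\varphi^p_X$ is functorial in $X$, commutes with extension of $F$, and is an isomorphism on the smooth locus.
\item The complex $\LL_X^p$ lies in $D^{\le0}_{\rm coh}(X)$, and $\H^0\LL^p_X=\Omega^p_X$.
\item The complex $\DB^p_X$ is bounded and lies in $D^{\ge0}_{\rm coh}(X)$. The sheaf $\H^0\DB^p_X$ is torsion-free \cite{HJ}.
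\end{itemize}
In particular, $C^p_X$ is bounded above, and its cohomology sheaves are coherent and supported on $X_{\sing}$.

In characteristic zero, $\LL^p$ can be computed from dg resolutions \cite{Qu,BV}. Let $S$ be a local ring of a smooth complex variety, and let $I\subset S$ be an ideal. Choose a Tate resolution $P\to S/I$. This is a dg algebra resolution that is free, as a graded-commutative $S$-algebra, on variables of positive homological degree. Then
\begin{equation}\label{eq:model}
\LL^p_{S/I}\simeq\Omega^p_{P/\CC},
\end{equation}
compatibly with maps of resolutions. Exterior powers are taken in the graded sense. So if $\ep$ is a variable of homological degree one, then $(d\ep)^p$ is a nonzero element of $\Omega^p_{P/\CC}$ of homological degree $p$.

For $I=(f)$ we can take $P=S[\ep]=S\oplus S\ep$, with $\partial\ep=f$. If $H$ is the hypersurface $f=0$, this gives
\begin{equation}\label{eq:LH-free}
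\LL^p_{H,x}\simeq\bigoplus_{i=0}^p\Big(\Omega_S^{p-i}\,(d\ep)^i\oplus\Omega^{p-i}_S\,\ep(d\ep)^i\Big).
\end{equation}
This is a complex of finite free $S$-modules in cohomological degrees $-p-1,\dots,0$. Its differential is built from $f$ and $df$. Equivalently,
\begin{equation}\label{eq:LH}
\LL^p_H\simeq\big[\O_H\xrightarrow{df}\Omega^1_Y|_H\xrightarrow{df}\cdots\xrightarrow{df}\Omega^p_Y|_H\big]
\end{equation}
in degrees $-p,\dots,0$, where $Y$ is the ambient smooth variety.

\subsection{\texorpdfstring{Background on $K$-regularity}{Background on K-regularity}}
We use the main results of \cite{CHW,CHWW} in the form recorded in \cite[Theorem 2.8, Remark 2.9]{Sh}.

\begin{theorem}[Corti\~nas--Haesemeyer--Walker--Weibel]\label{thm:CHWW}
An affine variety $X$ is $K_n$-regular if and only if $\H^jC^p_{X/\QQ}=0$ for all $p\ge0$ and all $j\ge p-n$.
\end{theorem}

The field $\QQ$ can be replaced by $F$; compare \cite[Section 4]{CHW}.

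\begin{lemma}\label{lem:base}
An affine variety $X$ over $F$ is $K_n$-regular if and only if
\begin{equation}\label{eq:Kn}
\H^jC^p_X=0\quad\text{for all }p\ge0\text{ and }j\ge p-n.
\end{equation}
In particular, $K_n$-regularity passes to affine open subsets, and it both ascends and descends along extensions of $F$.
\end{lemma}

\begin{proof}
Forms over $\QQ$ are filtered by the number of factors that come from $\Omega^1_{F/\QQ}$. This induces a finite filtration of $C^p_{X/\QQ}$ with graded pieces $\Omega^i_{F/\QQ}\otimes_FC^{p-i}_X$ for $0\le i\le p$; see \cite[Lemmas 4.1, 4.2]{CHW}. The piece with $i=0$ is a quotient.

Suppose that \eqref{eq:Kn} holds for all indices smaller than $p$. Then the pieces with $i\ge1$ have no cohomology in degrees $\ge p-n$. Hence $\H^jC^p_{X/\QQ}\simeq\H^jC^p_X$ for $j\ge p-n$. Both implications now follow from Theorem \ref{thm:CHWW} by induction on $p$.
\end{proof}

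\begin{theorem}[{Shen \cite[Theorem B]{Sh}}]\label{thm:Shen}
A $K_2$-regular affine local complete intersection over $F$ is regular.
\end{theorem}

\subsection{Background on the minimal exponent}\label{subsec:minexp}
Let $Y$ be a smooth irreducible complex variety of dimension $N$, and let $H=(f=0)$ be a reduced hypersurface. For $x\in H$, write $b_{f,x}(s)$ for the local Bernstein--Sato polynomial. The number $-\me_x(f)$ is the largest root of $b_{f,x}(s)/(s+1)$. By convention $\me_x(f)=\infty$ at smooth points of $H$.

The $\mathcal D_Y$-module $\mathcal M=\O_Y(*H)/\O_Y$ carries the pole order filtration and the Hodge filtration. Both vanish in negative indices. For $p\ge0$ they are
\[P_p\mathcal M=\O_Yf^{-p-1}/\O_Y\quad\supset\quad F_p\mathcal M=I_p(H)f^{-p-1}/\O_Y,\]
where $I_p(H)\subset\O_Y$ is the $p$-th Hodge ideal \cite{MP1}. For $G=F$ or $G=P$, consider the graded piece of the de Rham complex
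\[T^k_G=\big[\Omega_Y^{N-k}\otimes\Gr^G_0\mathcal M\to\cdots\to\Omega^N_Y\otimes\Gr^G_k\mathcal M\big],\]
placed in degrees $-k,\dots,0$. We say that $H$ is \emph{$k$-Du Bois} if $\Omega^p_H\to\DB^p_H$ is an isomorphism for all $p\le k$.

\begin{theorem}\label{thm:minexp}
Let $k\ge0$ be an integer.
\begin{enumerate}
\item \textup{(\cite{Sa,MP2,MOPW,JKSY})} The following are equivalent: $\me_x(f)\ge k+1$; $I_k(H)=\O_Y$ near $x$; $H$ is $k$-Du Bois near $x$.
\item \textup{(\cite{MOPW}; see also \cite[Theorem 2.3]{Sh})} If these conditions hold, every component of $H_{\sing}$ through $x$ has codimension at least $2k+2$ in $Y$.
\item \textup{(\cite[Section 2]{MOPW})} For every reduced $H$, there is an isomorphism
\[\DB^k_H\simeq\RHom_Y(T^k_F,\omega_Y)[k+1]\quad\text{in }D^b_{\rm coh}(Y).\]
\end{enumerate}
\end{theorem}

\section{A pointwise criterion for higher Du Bois hypersurfaces}\label{sec:hypersurface}

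We keep the notation of Section \ref{subsec:minexp}. Let $x$ be a singular closed point of $H$, and let $(S,\fm)=\O_{Y,x}$. For a complex $M$ on $Y$ we write
\[\Tor_i(M)=H^{-i}\big(M_x\otimes^{\mathbf L}_SS/\fm\big).\]
Since $f\in\fm^2$, the differential of \eqref{eq:LH-free} vanishes modulo $\fm$. Hence $\Tor_{k+1}(\LL^k_H)$ is one-dimensional, spanned by the class
\[\eta_k=[\ep(d\ep)^k].\]

\begin{proposition}\label{prop:criterion}
Let $k\ge0$, and suppose that $\me_x(f)\ge k$. If $\eta_k$ has nonzero image in $\Tor_{k+1}(\DB^k_H)$, then $\me_x(f)\ge k+1$.
\end{proposition}

\begin{proof}
After shrinking $Y$, we may assume that it has \'etale coordinates $y_1,\dots,y_N$ and that $I_p(H)=\O_Y$ for $p<k$. We use the coordinates to trivialize $\omega_Y$. Put
\[J=(f)\ \text{ if }k=0,\qquad J=\Big(f,\frac{\partial f}{\partial y_1},\dots,\frac{\partial f}{\partial y_N}\Big)\ \text{ if }k\ge1.\]

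\medskip\noindent\emph{Step 1: the top Ext sheaves.}
Up to nonzero scalars in the differentials, $T^k_P$ is the complex
\[\Omega_Y^{N-k}|_H\xrightarrow{df}\cdots\xrightarrow{df}\Omega^N_Y|_H.\]
Therefore $\H^0T^k_P=\O_Y/J$, and comparison with \eqref{eq:LH} gives
\[\LL^k_H\simeq\RHom_Y(T^k_P,\omega_Y)[k+1].\]
We have $F_p\mathcal M=P_p\mathcal M$ for $p<k$. So $T^k_F$ is a subcomplex of $T^k_P$, and the quotient is $\O_Y/I_k(H)$, placed in degree zero. It follows that $J\subset I_k(H)$ and $\H^0T^k_F=I_k(H)/J$.

Now apply Theorem \ref{thm:minexp}(3). The sheaves $\sExt^j_Y(\LL^k_H,\omega_Y)$ and $\sExt^j_Y(\DB^k_H,\omega_Y)$ vanish for $j>k+1$, and
\[\sExt_Y^{k+1}(\LL^k_H,\omega_Y)\simeq\O_Y/J,\qquad\sExt_Y^{k+1}(\DB^k_H,\omega_Y)\simeq I_k(H)/J.\]
Dualizing the inclusion $T^k_F\subset T^k_P$ gives a map $\psi\colon\LL^k_H\to\DB^k_H$ in $D^b_{\rm coh}(Y)$. It is an isomorphism away from $H_{\sing}$, and on $\sExt^{k+1}$ it induces the inclusion $I_k(H)/J\subset\O_Y/J$. We do not assume that $\psi$ is the natural map $\varphi=\varphi^k_H$.

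\medskip\noindent\emph{Step 2: use of the hypothesis.}
Let $M$ be a perfect complex with $\Ext^j_S(M_x,S)=0$ for $j>k+1$. Then $\Tor_{k+1}(M)$ is naturally dual to $\Ext_S^{k+1}(M_x,S)\otimes S/\fm$. So the hypothesis says that the map
\[\varphi^*\colon I_k(H)/J\to\O_Y/J\]
induced by $\varphi$ on $\sExt^{k+1}$ is nonzero modulo $\fm$. Its target is cyclic. By Nakayama's lemma, $\varphi^*$ is surjective after shrinking $Y$.

\medskip\noindent\emph{Step 3: the case $k=0$.}
The source of $\varphi^*$ is an ideal in the reduced ring $\O_H$, and $\varphi^*$ is an isomorphism on the smooth locus. Thus $\varphi^*$ is also injective. The complexes $T^0_F$ and $T^0_P$ are sheaves, so $\varphi$ is an isomorphism by duality. Hence $H$ is Du Bois, and $\me_x(f)\ge1$.

\medskip\noindent\emph{Step 4: the case $k\ge1$.}
At a generic point of $H_{\sing}=V(J)$, the module $\O_Y/J$ has finite length. By Step 2 it is a quotient of its submodule $I_k(H)/J$. So $I_k(H)=\O_Y$ at that point. Apply Theorem \ref{thm:minexp}(2) at a general closed point of each component of $H_{\sing}$. We find that $H_{\sing}$ has codimension at least $2k+1\ge k+2$ in $H$.

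The complex \eqref{eq:LH} is the beginning of the Koszul cochain complex on the partial derivatives of $f$. These generate an ideal of grade at least $k+2$ in $\O_H$. So \eqref{eq:LH} is a free $\O_H$-resolution of $\Omega^k_H$ of length $k$. Therefore $\LL^k_H\simeq\Omega^k_H$, and $\Omega^k_H$ has depth at least two at every point of $H_{\sing}$. Writing $u$ for the inclusion of the smooth locus of $H$, we get $\Omega^k_H=u_*u^*\Omega^k_H$.

Let $\chi$ be either $\varphi$ or $\psi$. The composition
\[\Omega^k_H\xrightarrow{\H^0\chi}\H^0\DB^k_H\longrightarrow u_*u^*\H^0\DB^k_H\]
is then an isomorphism. The second arrow is injective because $\H^0\DB^k_H$ is torsion-free. Hence $\H^0\chi$ is an isomorphism.

A map from a sheaf to an object of $D^{\ge0}$ is determined by its effect on $\H^0$. So $\psi$ is the composition of $\varphi$ with an automorphism of $\LL^k_H$. By Step 2, $\psi$ therefore induces a surjection on $\sExt^{k+1}$. By Step 1, this means that $I_k(H)=\O_Y$.
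\end{proof}

\section{\texorpdfstring{$K$-regularity and the minimal exponents of equations}{K-regularity and the minimal exponents of equations}}\label{sec:equations}

Let $X$ be a closed subvariety of a smooth irreducible affine complex variety $Y$. Fix a closed point $x\in X$, and put $(S,\fm)=\O_{Y,x}$. Let $I\subset\fj\subset S$ be the ideals of $X$ and $X_{\sing}$, and let $f\in I$.

To treat both parts of Theorem \ref{B} at once, we consider pairs $(B,\lambda)$ of the following kind:
\begin{equation}\label{eq:pair}
\begin{gathered}
B\text{ is a commutative $S$-algebra with }\fm B\ne B,\\
\lambda\colon I\to B\text{ is $S$-linear, and }\lambda(f)=1.
\end{gathered}
\end{equation}
If such a pair exists, then $f\notin\fm I$. This forces $f$ to be squarefree. Indeed, if $f=g^2h$ with $g\in\fm$, then $gh\in I$ because $I$ is radical, and so $f\in\fm I$. Thus $H=(f=0)$ is a reduced hypersurface containing $X$ near $x$.

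The next lemma needs no hypothesis on the singularities of $X$.

\begin{lemma}\label{lem:theta}
Given a pair as in \eqref{eq:pair} and $p\ge0$, there is a morphism
\[\theta\colon\LL^p_{X,x}\to B[p+1]\]
in $D(S)$ with the following property. The composition $\LL^p_{H,x}\to\LL^p_{X,x}\to B[p+1]$ is represented by the chain map on \eqref{eq:LH-free} that sends $\ep(d\ep)^p$ to $1$.
\end{lemma}

\begin{proof}
For $g\in I$ we have the following identity in $B$:
\begin{equation}\label{eq:lambda}
f\lambda(g)=\lambda(fg)=g\lambda(f)=g.
\end{equation}
Choose generators $f=f_1,f_2,\dots,f_r$ of $I$. Choose a Tate resolution $P\to S/I$ whose variables of degree one are $\ep=\ep_1,\ep_2,\dots,\ep_r$, with $\partial\ep_i=f_i$. The inclusion $S[\ep]\subset P$ is a model for $S/(f)\to S/I$.

Let $B[\ep]=B\otimes_SS[\ep]$. Define a map of graded $S$-algebras $\rho\colon P\to B[\ep]$ by sending $\ep_i$ to $\lambda(f_i)\ep$ and all variables of degree at least two to zero. We check on the variables that $\rho$ commutes with $\partial$.
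\begin{itemize}
\item In degree one, $\partial\rho(\ep_i)=\lambda(f_i)f=f_i$ by \eqref{eq:lambda}.
\item If $z$ has degree two, then $\partial z=\sum a_i\ep_i$ with $\sum a_if_i=0$. Hence $\rho(\partial z)=\lambda(\sum a_if_i)\,\ep=0$.
\item If $z$ has degree at least three, then $\rho(\partial z)=0$, because $B[\ep]$ vanishes in degrees at least two.
\end{itemize}
So $\rho$ induces an $S$-linear chain map
\[\Omega^p_{P/\CC}\to\Omega^p_{B[\ep]/B}=B\,\ep(d\ep)^p\oplus B\,(d\ep)^p.\]
The second summand is a subcomplex, and the quotient is $B[p+1]$. In view of \eqref{eq:model}, this defines $\theta$. It has the required property because $\rho(\ep)=\ep$.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose that $x\in X_{\sing}$. Let $(B,\lambda)$ be as in \eqref{eq:pair}, and suppose that $\fj B$ contains a $B$-regular sequence of length $t\ge0$. Let $k\ge0$. If
\[(\H^jC^p_X)_x=0\quad\text{for all }p\le k\text{ and }j\ge t-p-2,\]
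then $\me_x(f)\ge k+1$.
\end{theorem}

\begin{proof}
We may assume that $f\in\fm^2$, since otherwise $\me_x(f)=\infty$. By induction on $k$, we may also assume that $\me_x(f)\ge k$. For $k=0$ this is automatic.

We first recall a standard vanishing. If $M$ is an $S$-module killed by a power of $\fj$, then
\begin{equation}\label{eq:depth}
\Ext^a_S(M,B)=0\quad\text{for }a<t.
\end{equation}
To see this, let $b$ be the first member of the regular sequence. By induction on $t$ we have $\Ext_S^{a-1}(M,B/bB)=0$, so $b$ acts injectively on $\Ext^a_S(M,B)$. It also acts nilpotently, because $b\in\fj B$.

The complex $C=C^k_{X,x}$ is bounded above. So the group $\Ext_S^{k+2}(C,B)$ has a finite filtration by subquotients of the groups
\[\Ext_S^{k+2+j}(H^jC,B).\]
For $j\ge t-k-2$ these vanish by hypothesis. For $j<t-k-2$ they vanish by \eqref{eq:depth}. Hence $\Ext_S^{k+2}(C,B)=0$.

This group contains the obstruction to extending the map $\theta$ of Lemma \ref{lem:theta} along $\varphi^k_X$. We therefore obtain a commutative diagram in $D(S)$:
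\[\begin{tikzcd}
\LL^k_{H,x}\ar[r]\ar[d,"\varphi^k_H"']&\LL^k_{X,x}\ar[r,"\theta"]\ar[d,"\varphi^k_X"']&{B[k+1]}\\
\DB^k_{H,x}\ar[r]&\DB^k_{X,x}\ar[ru,dashed]&
\end{tikzcd}\]
Apply $\Tor_{k+1}$. The top row sends $\eta_k$ to the element $1$ of $B/\fm B$, which is nonzero. So $\eta_k$ has nonzero image in $\Tor_{k+1}(\DB^k_H)$, and Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{corollary}[$\implies$ Theorem \ref{B}]\label{cor:main}
Let $x$, $(B,\lambda)$ and $t$ be as in Theorem \ref{thm:main}. If $X$ is $K_n$-regular, then $\me_x(f)\ge\lfloor(n+t)/2\rfloor$.
\end{corollary}

\begin{proof}
Put $k=\lfloor(n+t)/2\rfloor-1$. There is nothing to prove if $k<0$. Otherwise, for $p\le k$ we have $t-p-2\ge p-n$. So the hypothesis of Theorem \ref{thm:main} follows from Lemma \ref{lem:base}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(1) If $X$ is smooth at $x$, then $I\cap\fm^2=\fm I$, and so $\me_x(f)=\infty$. Otherwise apply Corollary \ref{cor:main} with $B=S/\fm$ and $t=0$. For $\lambda$, take any linear form on $I/\fm I$ with value $1$ on $f$.

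(2) Take $B=\O_{\Lambda,x}$. This is a domain in which $f\ne0$, and we put $\lambda(g)=g/f$. Since $B$ is Cohen--Macaulay and $\fj B$ has height $t$, the ideal $\fj B$ contains a regular sequence of length $t$. Now apply Corollary \ref{cor:main}.
\end{proof}

\section{Application to Vorst's conjecture}

We keep the notation of Section \ref{sec:equations}. The following dimension count shows that a surplus of equations always produces a very singular one.

\begin{lemma}\label{lem:degeneracy}
Let $Z\subset Y$ be an irreducible closed subvariety of codimension $b$ through $x$. Let $g_0,\dots,g_b$ be functions on $Y$ that vanish on $Z$. Then there is a point $[\mu]\in\PP^b$ with the following property. The function $g=\sum\mu_ig_i$ and its differential $dg$ both vanish along a subvariety through $x$ of codimension at most $2b$ in $Y$.
\end{lemma}

\begin{proof}
Consider the closed set
\[W_0=\Big\{(z,[\mu])\in Z\times\PP^b\ :\ \sum\mu_i\,dg_i(z)=0\Big\}.\]
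At a smooth point $z$ of $Z$, the $b+1$ covectors $dg_i(z)$ lie in the conormal space, which has dimension $b$. So some irreducible component $W$ of $W_0$ dominates $Z$. By properness $W$ surjects onto $Z$, and hence contains a point $(x,[\mu])$. At this point, the fibre of $W\to\PP^b$ has dimension at least $\dim Z-b=\dim Y-2b$. Both $g$ and $dg$ vanish on this fibre.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $f_1,\dots,f_r\in I$ be linearly independent modulo $\fm I$, with $r\le n/2$. Shrink $Y$ so that they are defined on $Y$. Suppose that they do not form a regular sequence in $S$. Then their zero locus has a component $Z$ through $x$ of codimension $b\le r-1$.

Apply Lemma \ref{lem:degeneracy} to $Z$ and $f_1,\dots,f_{b+1}$. We obtain a minimal generator $f$ of $I$ whose hypersurface is singular in codimension at most $2r-2$ in $Y$ at $x$. On the other hand, $\me_x(f)\ge r$ by Theorem \ref{B}(1). This contradicts Theorem \ref{thm:minexp}(2).
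\end{proof}

Theorem \ref{C} already shows that a $K_{2c+2}$-regular variety of codimension $c$ is a local complete intersection. We gain one degree by taking for $B$ a chart of the blow-up of $I$.

\begin{proposition}\label{prop:lci}
Suppose that $I\subset S$ has height $c$ and that $X$ is $K_{2c+1}$-regular. Then $I$ is generated by a regular sequence.
\end{proposition}

\begin{proof}
We may assume that $x\in X_{\sing}$. Let $\Phi=\bigoplus_{i\ge0}I^i/\fm I^i$, and put $\ell=\dim\Phi$. By graded Noether normalization, there are $g_1,\dots,g_\ell\in I$ whose classes in $\Phi_1$ generate a polynomial subring over which $\Phi$ is finite. By Nakayama's lemma, the ideal $I'=(g_1,\dots,g_\ell)$ satisfies $I'I^i=I^{i+1}$ for large $i$. In particular $I'$ has radical $I$, and so $\ell\ge c$.

Suppose that $\ell\ge c+1$. Apply Lemma \ref{lem:degeneracy} to $g_1,\dots,g_{c+1}$ and a component of $X$ through $x$ of codimension $c$. We get a combination $f$ whose hypersurface is singular in codimension at most $2c$ in $Y$ at $x$. Its class $\bar f\in\Phi_1$ is not nilpotent, since it is a nonzero element of the polynomial subring. Put
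\[B=S[I/f]\subset S[1/f],\qquad\lambda(g)=g/f.\]
The ring $B/\fm B$ is the degree zero part of $\Phi[1/\bar f]$, so it is nonzero. Thus $(B,\lambda)$ is as in \eqref{eq:pair}. Moreover, $f\in\fj$ is a regular element of $B$. Corollary \ref{cor:main} with $t=1$ gives $\me_x(f)\ge c+1$. This contradicts Theorem \ref{thm:minexp}(2).

Hence $\ell=c$, and we conclude by the argument of Cowsik and Nori \cite{CN}. The ideal $I'$ is generated by a regular sequence, so all its associated primes are minimal. Let $\fp$ be one of them. Since $I$ is radical, $IS_\fp$ is the maximal ideal of the regular local ring $S_\fp$, whose associated graded ring is a polynomial ring. The relation $I'I^i=I^{i+1}$ then forces the $g_j$ to span $\fp S_\fp/\fp^2S_\fp$. So $I'S_\fp=IS_\fp$ for every associated prime $\fp$ of $I'$. Therefore $I'=I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
In characteristic zero we have
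\[\ecodim_xX=\dim_{\kappa(x)}\big(\Omega^1_{X/F}\otimes\kappa(x)\big)-\dim_xX,\]
where $\dim_xX$ is the largest dimension of a component through $x$. So the set
\[\Sigma=\{x\in X_{\sing}:\ecodim_xX\le c\}\]
is constructible, and its formation commutes with extension of $F$. We must show that $\Sigma$ is empty.

The variety $X$ is defined over a finitely generated subfield of $F$, and this subfield embeds in $\CC$. By Lemma \ref{lem:base}, we may therefore assume that $F=\CC$. If $\Sigma$ is not empty, it contains a closed point $x$.

Replace $X$ by an affine neighbourhood of $x$ that embeds in a smooth irreducible affine variety $Y$ with $\dim Y=\dim\fm_x/\fm_x^2$. The ideal of $X$ in $\O_{Y,x}$ has height $c'=\ecodim_xX\le c$. By Lemma \ref{lem:base}, $X$ is $K_{2c'+1}$-regular. By Proposition \ref{prop:lci}, it is a local complete intersection near $x$. Since $x$ is singular, we have $c'\ge1$, and so $X$ is $K_2$-regular. Theorem \ref{thm:Shen} now shows that $X$ is regular near $x$, a contradiction.
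\end{proof}

A Cohen--Macaulay local ring of multiplicity $e$ has embedding codimension at most $e-1$, by Abhyankar's inequality \cite{Ab}. This gives a bound in terms of the multiplicity alone.

\begin{corollary}
A $K_{2e-1}$-regular affine variety is regular at every Cohen--Macaulay point of multiplicity at most $e$.
\end{corollary}

When the subvariety $\Lambda$ in Theorem \ref{B} is large enough, the method reaches $K_2$.

\begin{corollary}\label{cor:K2}
Let $x$, $f$, $\Lambda$ and $t$ be as in Theorem \ref{B}(2), with no assumption on the $K$-regularity of $X$. Let $\sigma$ be the codimension in $Y$, at $x$, of the singular locus of the hypersurface $f=0$. If $\sigma$ is finite and $t\ge2\lfloor\sigma/2\rfloor$, then $X$ is not $K_2$-regular.
\end{corollary}

\begin{proof}
Otherwise Theorem \ref{B}(2) gives $\me_x(f)\ge\lfloor\sigma/2\rfloor+1$. This contradicts Theorem \ref{thm:minexp}(2).
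\end{proof}

\begin{example}
Let $X\subset\AA^N$ be the cone over a smooth nondegenerate projective variety that lies on a quadric $f=0$ of rank $\sigma$. By nondegeneracy, there are $v,w\in X$ on which the bilinear form of $f$ is nonzero. Let $\Lambda$ be the plane they span. Then $f|_\Lambda$ is a reduced equation of the two lines $\CC v$ and $\CC w$, both of which lie in $X$. So $f$ generates $I\O_{\Lambda,0}$, and $t=2$.

Since $\me_0(f)=\sigma/2$, Theorem \ref{B}(2) shows that $X$ is not $K_{2\lfloor\sigma/2\rfloor}$-regular. Thus one quadric of rank three rules out $K_2$-regularity, and one quadric of rank at most five rules out $K_4$-regularity.
\end{example}

\begin{example}\label{ex:Segre}
Equality in Theorem \ref{B}(2) also occurs for varieties that are not complete intersections. Let $X$ be the variety of $a\times b$ matrices of rank at most one, with $a\ge3$ and $b\ge2$. Kim, Perlman and Raychaudhury \cite[Theorems A and C]{KPR} show that $\Omega^p_X\simeq\DB^p_X$ for $p\le1$, and that $\H^j\DB^p_X=0$ for all $p$ and all $j>0$. By Lemma \ref{lem:base}, $X$ is $K_1$-regular.

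Let $f$ be a $2\times2$ minor, and let $\Lambda$ be the space of matrices supported on the corresponding block. Then $t=4$ and $\me_0(f)=2=\lfloor(1+4)/2\rfloor$.
\end{example}

\section{Further questions}

\noindent(1) Theorems \ref{A} and \ref{B} constrain a singular $K_n$-regular affine variety with $n$ large. At each singular point its embedding codimension is at least $n/2$. Over $\CC$, all its minimal equations have minimal exponent at least $\lfloor n/2\rfloor$.

\begin{question}
Is there an absolute constant $n$ such that every $K_n$-regular affine variety is regular? Can one take $n=2$?
\end{question}

\noindent(2) For $t=0$, Theorem \ref{thm:main} uses the vanishing of some negative cohomology sheaves of $\LL^p_X$. In Example \ref{ex:Segre}, its conclusion for $k=1$ holds for the minors, and there we only know that the underived forms agree with the Du Bois complexes.

\begin{question}
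Suppose that $\Omega^p_X\to\DB^p_X$ is an isomorphism for all $p\le k$. Does every minimal equation of $X$ define a $k$-Du Bois hypersurface?
\end{question}

A positive answer would lower the index in Theorem \ref{A} from $2c+1$ to $c+1$.

\medskip
\noindent(3) The map $\rho$ in the proof of Lemma \ref{lem:theta} is purely algebraic, whereas Proposition \ref{prop:criterion} depends on Hodge theory.

\begin{question}
Does Theorem \ref{A} hold in positive or mixed characteristic?
\end{question}

\end{document}
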